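\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Maximal functions along convex curves]{Maximal functions along convex curves: a characterization of $L^p$ boundedness for $p\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
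Let $M_\gamma$ be the maximal operator along a convex curve $(t,\gamma(t))$. We determine the curves for which $M_\gamma$ is bounded on $L^p(\R^2)$, $2\le p<\infty$. They are also the curves along which integrals of bounded functions can be differentiated. The criterion consists of a covering condition and a lacunarity condition on the tangent lines at $t=2^j$. It is valid for all $p>1$ if the slopes of these lines are lacunary of finite order. In general it fails for $p<3/2$, and every number in $(1,3/2)$ is the critical exponent of some convex curve.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\gamma:[0,\infty)\to\R$ be continuous and convex, with $\gamma(0)=0$, and let $\Gamma(t)=(t,\gamma(t))$. For functions on $\R^2$ we consider the maximal operator
\[
M_\gamma f(x)=\sup_{0<r\le 1}\frac1r\int_0^r|f(x-\Gamma(t))|\,dt
\]
and ask whether
\begin{equation}\label{diff}
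\lim_{r\to0}\frac1r\int_0^r f(x-\Gamma(t))\,dt=f(x)\quad\text{for almost every }x.
\end{equation}
No smoothness or curvature is assumed, and $\gamma'$ denotes the right derivative.

The question of which curves have these properties is one of the basic problems in the survey of Stein and Wainger \cite{SW}. Convexity alone is not enough, by an example of Str\"omberg (see \cite{Wa}). The positive results for convex curves are usually stated in terms of
\[
h(t)=t\gamma'(t)-\gamma(t).
\]
Nagel, Vance, Wainger and Weinberg \cite{NVWW1} characterized the convex curves for which the \emph{Hilbert transform} is bounded on $L^2$. For odd curves their condition is that $h(Ct)\ge 2h(t)$ for some $C>1$. In \cite{NVWW2} they showed that this doubling condition is sufficient for the $L^2$ boundedness of $M_\gamma$. For curves with $\gamma'(0)=0$, boundedness for all $p>1$ was obtained by Carlsson et al.\ \cite{C+} when $\gamma'(Ct)\ge2\gamma'(t)$, and by Carbery, Christ, Vance, Wainger and Watson \cite{CCVWW} when $th'(t)\ge ch(t)$. See also \cite{CZ}, and \cite{Zh} for recent work on the Heisenberg group. Seeger and Wright \cite{SeW} characterized $L^2$ boundedness for a different operator, formed with the dyadic dilates of a fixed convex curve. To our knowledge, no necessary and sufficient condition for $M_\gamma$ has been found for any $p<\infty$.

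We give such a condition for $p\ge2$. The argument resembles that in the paper of Guo, Roos, Seeger and Yung \cite{GRSY} on families of homogeneous curves. There a set of parameters is cut into lacunary blocks, the blocks are measured by covering numbers, and they are reassembled by Littlewood--Paley theory and the bootstrapping argument of Nagel, Stein and Wainger \cite{NSW}. We follow their use of bootstrapping for $p<2$, with the tangent lines of a single curve as the parameters.

For integers $j\le 0$ put
\[
a_j=\gamma'(2^j),\qquad h_j=h(2^j).
\]
Both sequences are nondecreasing, and $x_2=a_jx_1-h_j$ is the tangent line at $\Gamma(2^j)$. For $a\in\R$ and $\ell>0$ let
\[
H(a,\ell)=\{h_j:\ j\le0,\ 2^j|a_j-a|\le \ell\}.
\]
With $N(\Omega,\ell)$ the least number of closed intervals of length $\ell$ that cover $\Omega$, define
\begin{equation}\label{Ndef}
\fN(\gamma)=\sup_{a\in\R}\,\sup_{\ell>0}N(H(a,\ell),\ell).
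\end{equation}
The finiteness of $\fN(\gamma)$ is the cross-section condition of Nagel and Stein \cite{NS}, imposed on all one-dimensional projections of the curve.

Our second quantity measures lacunarity. Every nonempty set $\Omega\subset\R$ is said to have \emph{order} at least $0$. It has order at least $n+1$ if it contains two subsets $\Omega_0,\Omega_1$ of order at least $n$ such that
\begin{equation}\label{split}
\dist(\Omega_0,\Omega_1)>\max\{\diam\Omega_0,\diam\Omega_1\}.
\end{equation}
The order of $\Omega$ is the supremum of the admissible $n$. It is $0$ for a point and $1$ for $\{2^j:j\in\Z\}$. It is infinite for a Cantor set and for $\{1/k:k\ge1\}$. This is a variant of the order of lacunarity of Sj\"ogren and Sj\"olin \cite{SS} and of the splitting number of Bateman \cite{Ba}. We set
\[
\fD(\gamma)=\text{order of }\{h_j:j\le0\},\qquad \fS(\gamma)=\text{order of }\{a_j:j\le0\}.
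\]

\begin{thm}\label{main}
The following statements are equivalent.

(i) $M_\gamma$ is bounded on $L^p(\R^2)$ for all $p\ge2$.

(ii) $M_\gamma$ is bounded on $L^p(\R^2)$ for some $p<\infty$.

(iii) \eqref{diff} holds for the indicator function of every measurable set.

(iv) $\fN(\gamma)<\infty$ and $\fD(\gamma)<\infty$.
\end{thm}

For $p\ge2$, boundedness thus depends only on the tangent lines at the dyadic points. The range $1<p<2$ behaves differently.

\begin{thm}\label{slopes}
Suppose that $\fS(\gamma)<\infty$ and let $1<p<\infty$. Then $M_\gamma$ is bounded on $L^p(\R^2)$ if and only if $\fN(\gamma)<\infty$.
\end{thm}

\begin{thm}\label{crit}
Let $1<p_0<3/2$. There is a convex $\gamma$, equal to $t\log_2t$ near each point $2^j$, such that $M_\gamma$ is bounded on $L^p(\R^2)$ if and only if $p\ge p_0$.
\end{thm}

The curves in Theorem \ref{crit} all have the same sequences $(a_j)$ and $(h_j)$, and they satisfy (iv). Hence no criterion in terms of these sequences can be valid for any $p<3/2$. Earlier counterexamples for $p\ne2$ related to the doubling of $h$ are in \cite{CCVWW} and \cite{Ch}. We do not obtain a characterization for general convex curves when $p<2$. In particular, we do not decide whether (iv) is sufficient for $3/2\le p<2$.

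The following examples are verified at the end of \S\ref{sec:red}. If $h(Ct)\ge2h(t)$, then $\fN$ and $\fD$ are finite. If $\gamma'(0)=0$ and $\gamma'(Ct)\ge2\gamma'(t)$, then $\fN$ and $\fS$ are finite. So Theorems \ref{main} and \ref{slopes} contain the maximal theorems of \cite{NVWW2} and \cite{C+}, respectively. Neither of the quantities in (iv) controls the other: for each $n$ there is a polygon with $\fN\le4$ and $\fD\ge n$, and a polygon with $\fD=1$ and $\fN\ge n$.

The proofs yield the following bounds for the operator norm.

\begin{thm}\label{quant}
Write $\fN,\fD,\fS$ for $\fN(\gamma),\fD(\gamma),\fS(\gamma)$. Then
\begin{align}
\|M_\gamma\|_{L^2\to L^2}&\le (C\fN)^{(\fD+1)/2},\label{up2}\\
\|M_\gamma\|_{L^p\to L^p}&\le (C_p\fN^{2/p})^{\fS+1},&&1<p<2,\label{upp}\\
\|M_\gamma\|_{L^p\to L^p}&\ge c_p\Big(\fN+\frac{\fD}{\log(2+\fD)}\Big)^{1/p},&&1\le p<\infty.\label{low}
\end{align}
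The constants do not depend on $\gamma$, and the right side of \eqref{low} is infinite if $\fN$ or $\fD$ is.
\end{thm}

Since $M_\gamma$ is bounded on $L^\infty$, Theorem \ref{slopes} and the implication (iv)$\Rightarrow$(i) follow from Theorem \ref{quant} by interpolation. The implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii) is the usual density argument.

\medskip
\emph{Structure of the paper.} In \S\ref{sec:red} we collect the geometric facts and define the blocks. We prove \eqref{up2} in \S\ref{sec:L2} and \eqref{upp} in \S\ref{sec:boot}. Both inductions are relatives of the almost orthogonality principles for directional maximal operators in \cite{ASV} and \cite{Al}. In \S\ref{sec:low} we prove \eqref{low}, the implication (iii)$\Rightarrow$(iv), and Theorem \ref{crit}. The lower bound in terms of $\fD$ uses critical percolation on a tree, an idea that Bateman and Katz \cite{BK} introduced for Kakeya sets (see also \cite{Ba}, and \cite{Le} for recent necessary conditions in that setting).

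\section{Basic reductions}\label{sec:red}

For $j<0$ let $I_j=[2^j,2^{j+1}]$ and define a probability measure $\mu_j$ by
\[
\langle\mu_j,f\rangle=2^{-j}\int_{I_j}f(\Gamma(t))\,dt .
\]
Then
\begin{equation}\label{dyadic}
\tfrac12M_\gamma f\le\sup_{j<0}\mu_j*|f|\le 2M_\gamma f .
\end{equation}
By an \emph{interval of indices} we mean a finite set $J$ of consecutive negative integers. We put $J^*=J\cup\{1+\max J\}$ and
\[
M_Jf=\max_{j\in J}\mu_j*|f|,\qquad B_p(J)=\|M_J\|_{L^p\to L^p}.
\]
The number $B_p(J)$ is finite, and for the upper bounds it suffices to estimate it uniformly in $J$. The constants implicit in $\lc$ depend at most on $p$.

Since $dh=t\,d\gamma'$, we have
\begin{equation}\label{ah}
2^i(a_j-a_i)\le h_j-h_i\le 2^j(a_j-a_i),\qquad i\le j.
\end{equation}
By convexity, for $t\in I_j$,
\begin{equation}\label{tangent}
0\le\gamma(t)-a_jt+h_j\le 2^j(a_{j+1}-a_j)\le h_{j+1}-h_j .
\end{equation}
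It follows that
\begin{equation}\label{thin}
|\gamma(t)-at+h_j|\le 2^{j+1}(a-a_j)\qquad\text{if } t\in I_j \text{ and } a\ge a_{j+1}.
\end{equation}
From \eqref{ah} we also see that
\begin{equation}\label{right}
\diam\{h_j:\ 0\le 2^j(a_j-a)\le\ell\}\le\ell .
\end{equation}

The decay of $\widehat{\mu_j}$ is governed by
\[
v_j(a)=2^j\dist(a,[a_j,a_{j+1}]).
\]

\begin{lem}\label{count}
(i) If $\xi_2\ne0$, then $|\widehat{\mu_j}(\xi)|\lc\big(|\xi_2|\,v_j(-\xi_1/\xi_2)\big)^{-1}$.

(ii) For $a\in\R$ and $\ell>0$ we have $\#\{j<0:\ell<v_j(a)\le2\ell\}\lc\fN$.
\end{lem}

\begin{proof}
On $I_j$ the phase $\xi_1t+\xi_2\gamma(t)$ has the monotone derivative $\xi_2(\gamma'(t)+\xi_1/\xi_2)$. So (i) is van der Corput's lemma.

If $a<a_j$, then $v_{j+1}(a)\ge2v_j(a)$, so at most one such index is counted in (ii). For the counted indices with $a>a_{j+1}$ put
\[
y_j=2^{j+1}a-\gamma(2^{j+1})=h_{j+1}+2v_j(a).
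\]
If $i<j$ are two of them, then $y_j-y_i\ge\int_{I_j}(a-\gamma')\ge v_j(a)>\ell$. Moreover $h_{j+1}\in H(a,4\ell)$ and $|y_j-h_{j+1}|\le4\ell$. The $\ell$-separated points $y_j$ therefore lie in $\fN$ intervals of length $12\ell$.
\end{proof}

We next define the blocks. Let $(b_j)$ be one of the sequences $(h_j)$, $(a_j)$. Let $J$ be an interval of indices, and let $c=b_{j_0}$ for some $j_0\in J^*$. With $\tau=5/4$ and $k\in\Z$ put $W_k^\pm=c\pm[\tau^k,\tau^{k+1})$ and
\[
S_k^+=\{j\in J:b_{j+1}\in W_k^+\},\qquad S_k^-=\{j\in J:b_j\in W_k^-\}.
\]
We call the nonempty sets among these the \emph{blocks around $c$}. They are intervals of indices, and together with $S^0=\{j\in J:b_j=b_{j+1}=c\}$ they partition $J$.

By \eqref{ah} and \eqref{tangent}, the part of the curve belonging to $S^0$ is a line segment. Hence $M_{S^0}$ is dominated by a translate of a one-dimensional Hardy--Littlewood operator, and
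\begin{equation}\label{segment}
B_p(S^0)\lc1,\qquad 1<p\le2.
\end{equation}
This also covers the case that $\{b_j:j\in J^*\}$ has order $0$.

For a block $S_k^\pm$, let $K_k^\pm$ be the convex hull of $\{b_j:j\in (S_k^\pm)^*\}$.

\begin{lem}\label{blocks}
(i) Fix the sign. If an interval $U$ meets $K_k^\pm$ and $K_{k'}^\pm$, where $k<k'$, then $U$ meets $W_k^\pm$.

(ii) Suppose that $\Omega=\{b_j:j\in J^*\}$ has order $n\ge1$. Then $c$ can be chosen so that each block is the union of a single index and a possibly empty interval $S$ for which $\{b_j:j\in S^*\}$ has order less than $n$.
\end{lem}

\begin{proof}
The endpoint of $K_k^\pm$ farther from $c$ belongs to $W_k^\pm$, and it lies between $K_k^\pm$ and $K_{k'}^\pm$. This gives (i).

For (ii), choose a subset $\Omega_0\subset\Omega$ of order $n$ with minimal diameter, and let $c\in\Omega_0$. Suppose that $\Omega_1=\Omega\cap W_k^\pm$ had order $n$. Then $\diam\Omega_0\le\diam\Omega_1\le\tau^k/4$ and $\dist(\Omega_0,\Omega_1)\ge3\tau^k/4$. So $\Omega$ would have order at least $n+1$. Thus each set $\Omega\cap W_k^\pm$ is empty or has order less than $n$. Now remove the first index from $S_k^+$ and the last index from $S_k^-$. The remaining interval $S$ satisfies $b_j\in W_k^\pm$ for all $j\in S^*$.
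\end{proof}

Throughout, $\phi$ is an even Schwartz function on $\R$ such that $0\le\widehat\phi\le1$, $\widehat\phi=1$ on $[-1,1]$, and $\widehat\phi$ is supported in $[-2,2]$.

\medskip
\emph{The examples.} We note two facts. First, by \eqref{ah},
\begin{equation}\label{left}
h_j-h_i\le2^{j-i}\ell\qquad\text{if } i<j,\quad a_j\le a,\quad 2^i(a-a_i)\le\ell.
\end{equation}
Second, if a subset of $[0,\infty)$ has order at least $n+1$, then the right one of the two sets in \eqref{split} lies in an interval $[x,2x)$ and has at least $2^n$ points.

Suppose that $h_{j+m}\ge2h_j$ for all $j\le-m$. Then $\fD<\infty$ by the second fact. If $2^j|a_j-a|\le\ell$, $j\le -m$ and $a_{j+m}\le a$, then $h_j\le h_{j+m}-h_j\le2^m\ell$ by \eqref{left}. At most $m$ further indices satisfy $a_j\le a$, and the rest are covered by \eqref{right}. Hence $\fN<\infty$.

If $\gamma'(0)=0$ and $\gamma'(Ct)\ge2\gamma'(t)$, then $\fS<\infty$ by the second fact. Also $h(Ct)-h(t)\ge t\gamma'(t)\ge h(t)$, so that $\fN<\infty$.

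Any nondecreasing sequence $(h_j)$ that vanishes for large negative $j$ comes from a polygon with $a_j-a_{j-1}=2^{-j}(h_j-h_{j-1})$. Let $n\ge2$ and $T=2^{2^n+2}$. For $\epsilon_i\in\{0,1\}$ put
\[
h_j=\sum_{i=0}^{n-1}\epsilon_iT^i\quad\text{when}\quad j+2^n-1=\sum_{i=0}^{n-1}\epsilon_i2^i,
\]
and let $h_j=0$ for $j\le-2^n$. Clearly $\fD\ge n$. Consider the indices $j>-2^n$ with $0\le2^j(a-a_j)\le\ell$, and let $r$ be the highest digit in which two of them differ. By \eqref{left}, $T^r/2\le2^{2^n}\ell$, that is, $\ell\ge2T^{r-1}$. The corresponding $h_j$ are therefore covered by two intervals of length $\ell$. Adding the point $0$ and using \eqref{right}, we get $\fN\le4$.

Finally, let $h_j=2^k$ for $(k-1)n<j+n^2\le kn$ and $1\le k\le n$, and let $h_j=0$ for $j\le-n^2$. Then $\fD=1$. The first index $j$ with $h_j=2^k$ satisfies
\[
2^j(a_0-a_j)=\sum_{k'=k+1}^n2^{(k-k')n+k'-1}\le1 .
\]
Thus $H(a_0,1)\supset\{2,4,\dots,2^n\}$ and $\fN\ge n$.

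\section{The $L^2$ estimate}\label{sec:L2}

In this section we use the blocks for the sequence $(h_j)$.

\begin{prop}\label{L2prop}
Let $J$ be an interval of indices, let $c=h_{j_0}$ with $j_0\in J^*$, and suppose that $B_2(S)\le A$ for all blocks $S$ around $c$, where $A\ge1$. Then
\[
B_2(J)\lc\fN^{1/2}A.
\]
\end{prop}

By \eqref{segment}, Lemma \ref{blocks}(ii) and induction, the proposition gives $B_2(J)\le(C\fN)^{(n+1)/2}$, where $n$ is the order of $\{h_j:j\in J^*\}$. This proves \eqref{up2}.

We fix the sign and write $S_k$ for $S_k^\pm$. Let $\Phi_k$ be the operator with multiplier $\widehat\phi(\tau^k\xi_2)$. We begin with the low frequencies.

\begin{lem}\label{lowfreq}
We have $\big\|\sup_k\max_{j\in S_k}|\mu_j*\Phi_kf|\big\|_2\lc\|f\|_2$.
\end{lem}

\begin{proof}
For $j\in S_k$ put $r_j=\tau^k$. Let $\bar a_j=a_j$ if the sign is $+$, and $\bar a_j=a_{j_0}$ if it is $-$. We claim that
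\begin{equation}\label{inbox}
|\gamma(t)-\bar a_jt+c|\le4r_j,\qquad t\in I_j .
\end{equation}
For the sign $+$, the left side is at most $h_{j+1}-c$, by \eqref{tangent}. For the sign $-$ we have $j<j_0$, and by \eqref{thin} and \eqref{ah} the left side is at most
\[
2^{j+1}(a_{j_0}-a_j)+(c-h_j)\le3(c-h_j).
\]
This proves \eqref{inbox}. Consequently
\[
|\mu_j*\Phi_kf(x)|\lc\sum_{m\ge0}\frac{2^{-m}}{|R_{j,m}|}\int_{R_{j,m}}|f(x+(0,c)-y)|\,dy,
\]
where
\[
R_{j,m}=\{y:|y_1|\le2^{j+1},\ |y_2-\bar a_jy_1|\le2^mr_j\}.
\]

For the sign $-$, a single shear maps all these parallelograms to rectangles parallel to the axes, and we apply the strong maximal theorem.

For the sign $+$ and $i<j$ we have $r_i\le r_j$ and
\[
2^{i+1}(a_j-a_i)\le2(h_j-c)\le3r_j .
\]
Hence $R_{i,m}\subset4R_{j,m}$. The Vitali covering argument, with the largest index selected first, shows that the maximal operator for the family $\{R_{j,m}\}_j$ is of weak type $(1,1)$ with an absolute constant. It is therefore bounded on $L^2$ uniformly in $m$.
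\end{proof}

\begin{proof}[Proof of Proposition \ref{L2prop}]
For $\xi_2\ne0$ we write $a=-\xi_1/\xi_2$ and $\ell=1/|\xi_2|$. Let
\[
\Xi_k=\{\xi:\ \ell\le\tau^k,\ v_j(a)\le\ell\text{ for some }j\in S_k\}.
\]
Define $P_k$ and $R_k$ by the multipliers
\[
\one_{\Xi_k}(\xi)\big(1-\widehat\phi(\tau^k\xi_2)\big)\qquad\text{and}\qquad\big(1-\one_{\Xi_k}(\xi)\big)\big(1-\widehat\phi(\tau^k\xi_2)\big).
\]
Then $I=\Phi_k+P_k+R_k$. The contribution of the $\Phi_k$ was estimated in Lemma \ref{lowfreq}.

Next we show that
\begin{equation}\label{overlap}
\sum_k\one_{\Xi_k}\lc\fN .
\end{equation}
Fix $\xi$. At most one index satisfies $a_j<a<a_{j+1}$. For every other index with $v_j(a)\le\ell$, one of $h_j$, $h_{j+1}$ belongs to $H(a,2\ell)$. Cover this set by $\fN$ intervals $U$ of length $2\ell$. With at most one exception, each $k$ with $\xi\in\Xi_k$ is such that $K_k^\pm$ meets one of the $U$. An interval of length $2\ell$ meets only $O(1)$ of the sets $W_k^\pm$ with $\tau^k\ge\ell$. By Lemma \ref{blocks}(i), it meets only $O(1)$ of the corresponding sets $K_k^\pm$. This proves \eqref{overlap}. By Plancherel's theorem,
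\[
\Big\|\sup_k\max_{j\in S_k}|\mu_j*P_kf|\Big\|_2^2\le\sum_k\|M_{S_k}P_kf\|_2^2\lc\fN A^2\|f\|_2^2 .
\]

On the support of the multiplier of $R_k$ we have $\ell\le\tau^k$. Wherever this multiplier is nonzero, it follows that $v_j(a)>\ell$ for all $j\in S_k$. By Lemma \ref{count},
\[
\sum_{j:\,v_j(a)>\ell}|\widehat{\mu_j}(\xi)|^2\lc\sum_{m\ge0}4^{-m}\,\#\{j:2^m\ell<v_j(a)\le2^{m+1}\ell\}\lc\fN .
\]
Hence
\[
\sum_k\sum_{j\in S_k}\|\mu_j*R_kf\|_2^2\lc\fN\|f\|_2^2 .
\]
We add the estimates for the two signs and \eqref{segment} to complete the proof.
\end{proof}

\section{A bootstrapping argument for $p<2$}\label{sec:boot}

Now we use the blocks for the sequence of slopes $(a_j)$. The next proposition holds for every convex curve with $\fN<\infty$. It reduces the $L^p$ problem to the parts of the curve on which the slope stays in one lacunary interval.

\begin{prop}\label{Lpprop}
Let $1<p<2$. Let $J$ be an interval of indices, let $c=a_{j_0}$ with $j_0\in J^*$, and suppose that $B_p(S)\le A$ for all blocks $S$ around $c$, where $A\ge1$. Then
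\[
B_p(J)\lc\fN^{2/p}A .
\]
\end{prop}

As before, \eqref{upp} follows from this by \eqref{segment}, Lemma \ref{blocks}(ii) and induction on the order of $\{a_j:j\in J^*\}$.

Replacing $\gamma(t)$ by $\gamma(t)-ct$ conjugates our operators by a shear and does not change $(h_j)$ or $\fN$. So we may assume that $c=0$.

Two lemmas are needed. The first is the maximal theorem of Nagel and Stein \cite{NS}, and we include the short proof. For functions on $\R$ let
\[
\cN g(y)=\sup_{\ell>0}\ \sup_{b\in H(0,\ell)}\frac1{2\ell}\int_{-\ell}^{\ell}|g(y+b+z)|\,dz .
\]

\begin{lem}\label{NSlem}
For $1<p<\infty$ we have $\|\cN g\|_p\lc\fN^{1/p}\|g\|_p$.
\end{lem}

\begin{proof}
Let $g\in L^1$, and let $O$ be the open set where the uncentered Hardy--Littlewood maximal function of $g$ exceeds $\lambda$. If $\cN g(y)>\lambda$, then for some $\ell$ and some $b\in H(0,\ell)$ the interval $y+b+(-\ell,\ell)$ lies in a component $U$ of $O$. Since $\ell\le|U|$, we get $y\in U-H(0,|U|)$. This set has measure at most $2\fN|U|$. Summing over the components gives
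\[
|\{\cN g>\lambda\}|\le2\fN|O|\lc\fN\lambda^{-1}\|g\|_1 .
\]
Now interpolate with the trivial $L^\infty$ bound.
\end{proof}

The second lemma is the positivity step in the bootstrapping argument. We use it in the form due to Christ (see \cite{Ca}), as in \cite[\S3]{GRSY}. Write $B=B_p(J)$ and note that $1\le B<\infty$.

\begin{lem}\label{vector}
Let $S_k$ be blocks, and let $1/q=(1+1/p)/2$. Then
\begin{align}
\Big\|\Big(\sum_k|M_{S_k}g_k|^2\Big)^{1/2}\Big\|_p&\le A^{p/2}B^{1-p/2}\Big\|\Big(\sum_k|g_k|^2\Big)^{1/2}\Big\|_p,\label{vec1}\\
\Big\|\Big(\sum_{j\in J}|\mu_j*g_j|^2\Big)^{1/2}\Big\|_q&\le B^{1/2}\Big\|\Big(\sum_{j\in J}|g_j|^2\Big)^{1/2}\Big\|_q.\label{vec2}
\end{align}
\end{lem}

\begin{proof}
By positivity, both maps have norm at most $B$ on $L^p(\ell^\infty)$. The first has norm at most $A$ on $L^p(\ell^p)$, and the second has norm at most $1$ on $L^1(\ell^1)$. Linearize the maxima and interpolate.
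\end{proof}

\begin{proof}[Proof of Proposition \ref{Lpprop}]
We discard the indices with $a_j=0$ or $a_{j+1}=0$. They consist of $S^0$ and at most two further indices, so they contribute $O(1)$ to $B$. Fix the sign, and let $S_k$ be what remains of $S_k^\pm$. For $j\in S_k$ we then have
\[
v_j:=v_j(0)=2^j\min\{|a_j|,|a_{j+1}|\}>0 .
\]
For nonempty $S_k$, let $\alpha_k>0$ and $\beta_k$ be the smallest and the largest of the numbers $|a_j|$, $j\in S_k^*$. Put
\[
\chi_k(s)=\widehat\phi\big(s/(2\beta_k)\big)-\widehat\phi(4s/\alpha_k),\qquad s>0 .
\]
This function equals $1$ on $[\alpha_k/2,2\beta_k]$ and is supported in $[\alpha_k/4,4\beta_k]$. If $\chi_k(s)\ne0$, then $[\alpha_k,\beta_k]$ meets $[s/4,4s]$. By Lemma \ref{blocks}(i), the supports of the $\chi_k$ have bounded overlap.

Let $\Sigma_k$ have the multiplier $\chi_k(|\xi_1/\xi_2|)$. We apply the Marcinkiewicz multiplier theorem \cite[Chapter IV]{St} to $\sum_k\pm\Sigma_k$ and average over the signs. This gives
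\begin{equation}\label{sectorLP}
\Big\|\Big(\sum_k|\Sigma_kf|^2\Big)^{1/2}\Big\|_p\lc\|f\|_p .
\end{equation}

For $l\ge0$ let $\Psi_{j,l}$ have the multiplier $\widehat\phi(2^{j-l}\xi_1)\,\widehat\phi(2^{-l}v_j\xi_2)$. For $j\in S_k$ we decompose
\begin{equation}\label{decomp}
\mu_j*f=\mu_j*\Sigma_kf+\mu_j*\Psi_{j,0}(f-\Sigma_kf)+\sum_{l\ge0}\mu_j*Q_{j,l}f,
\end{equation}
where $Q_{j,l}=(\Psi_{j,l+1}-\Psi_{j,l})(I-\Sigma_k)$.

\smallskip
\emph{The first term.} By \eqref{vec1} and \eqref{sectorLP},
\begin{equation}\label{term1}
\Big\|\sup_k\max_{j\in S_k}|\mu_j*\Sigma_kf|\Big\|_p\lc A^{p/2}B^{1-p/2}\|f\|_p .
\end{equation}

\smallskip
\emph{The second term.} Let $M^{(1)}$ be the Hardy--Littlewood operator in the first variable, and let $\cN$ act in the second. We claim that
\begin{equation}\label{domN}
|\mu_j*\Psi_{j,0}g|\lc\cN M^{(1)}g .
\end{equation}
The first variable is smoothed at scale $2^j$ and is shifted by at most $2^{j+1}$. Hence, with $G=M^{(1)}g(x_1,\cdot)$,
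\[
|\mu_j*\Psi_{j,0}g(x)|\lc2^{-j}\int_{I_j}\int G(x_2-\gamma(t)-v_jz)\,|\phi(z)|\,dz\,dt .
\]
Let $i=j$ if the sign is $+$, and $i=j+1$ if it is $-$. Then $2^i|a_i|\le2v_j$, and so
\[
|\gamma(2^i)+h_i|\le2v_j .
\]
On $I_j$ the function $\gamma$ is monotone, and $|\gamma'|$ does not decrease as $t$ moves away from $2^i$. The image of $2^{-j}dt$ under $\gamma$ is therefore an average of uniform distributions on intervals with one endpoint at $\gamma(2^i)$.

Take one of these intervals, of length $s$, and put $\ell=s+2v_j$. The convolution of its uniform distribution with $v_j^{-1}|\phi(\cdot/v_j)|$ is bounded at $y$ by $C\ell^{-1}(1+|y+h_i|/\ell)^{-3}$. Since $h_i\in H(0,2^m\ell)$ for all $m\ge0$, we obtain \eqref{domN}.

By \eqref{domN}, Lemma \ref{NSlem} and \eqref{sectorLP},
\begin{equation}\label{term2}
\begin{split}
\Big\|\sup_k\max_{j\in S_k}|\mu_j*\Psi_{j,0}(f-\Sigma_kf)|\Big\|_p
&\lc\fN^{1/p}\Big\||f|+\sup_k|\Sigma_kf|\Big\|_p\\
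&\lc\fN^{1/p}\|f\|_p .
\end{split}
\end{equation}

\smallskip
\emph{The third term.} On the support of the multiplier of $Q_{j,l}$ we have
\begin{equation}\label{annulus}
2^l\le\max\{2^j|\xi_1|,\,v_j|\xi_2|\}\le2^{l+2}.
\end{equation}
By Lemma \ref{count}(ii), for fixed $l$ and $\xi$ this holds for $O(\fN)$ indices $j$. So the argument for \eqref{sectorLP} gives
\[
\Big\|\Big(\sum_j|Q_{j,l}f|^2\Big)^{1/2}\Big\|_q\lc\fN\|f\|_q,
\]
uniformly in $l$. By \eqref{vec2},
\begin{equation}\label{Lq}
\Big\|\Big(\sum_j|\mu_j*Q_{j,l}f|^2\Big)^{1/2}\Big\|_q\lc\fN B^{1/2}\|f\|_q .
\end{equation}

Where the multiplier of $Q_{j,l}$ is nonzero we also have $|\xi_1/\xi_2|\notin[\alpha_k/2,2\beta_k]$. Thus, for almost every $t\in I_j$,
\[
|\xi_1+\gamma'(t)\xi_2|\ge\tfrac12\max\{|\xi_1|,|\gamma'(t)\xi_2|\}\ge2^{l-j-1},
\]
by \eqref{annulus}. Van der Corput's lemma gives $|\widehat{\mu_j}(\xi)|\lc2^{-l}$, and therefore
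\begin{equation}\label{L2decay}
\Big\|\Big(\sum_j|\mu_j*Q_{j,l}f|^2\Big)^{1/2}\Big\|_2\lc\fN^{1/2}2^{-l}\|f\|_2 .
\end{equation}
Since $1/p=(2-p)/q+(p-1)/2$, interpolation between \eqref{Lq} and \eqref{L2decay} yields
\begin{equation}\label{term3}
\Big\|\max_j|\mu_j*Q_{j,l}f|\Big\|_p\lc\fN\,2^{-(p-1)l}B^{1-p/2}\|f\|_p .
\end{equation}

\smallskip
We insert \eqref{term1}, \eqref{term2} and \eqref{term3} in \eqref{decomp} and sum in $l$. As $A$, $B$ and $\fN$ are at least $1$, the result is
\[
B\lc\fN A^{p/2}B^{1-p/2}.
\]
Since $B$ is finite, it follows that $B\lc\fN^{2/p}A$.
\end{proof}

\section{Lower bounds}\label{sec:low}

\subsection{Small sets that contain many arcs}

Both necessary conditions come from the following statement.

\begin{prop}\label{random}
There is an absolute constant $C$ with the following property. Let $0<\eps<1$, and suppose that $\fN\ge C\eps^{-1}$ or that $\fD\ge C\eps^{-1}\log(2/\eps)$. Then there is a random set $E\subset\R^2$ such that, for every $x\in\R^2$,
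\begin{equation}\label{prob}
\bbP(x\in E)\le\eps,\qquad \bbP\big(x-\Gamma(I_j)\subset E\text{ for some }j<0\big)\ge\tfrac12 .
\end{equation}
\end{prop}

\begin{proof}
\emph{The case of large $\fN$.} Let $K=\lceil6/\eps\rceil$, and choose $a$ and $\ell$ such that $N(H(a,\ell),\ell)\ge K+2$. From the indices that define $H(a,\ell)$ remove those with $a_j\ge a$, and also the largest index with $a_j<a$. By \eqref{right}, the covering number drops by at most $2$. We can therefore find $K$ indices $j<0$ with
\[
a_{j+1}<a,\qquad 2^j(a-a_j)\le\ell,
\]
for which the $h_j$ differ pairwise by more than $\ell$.

Select each interval $[i\ell,(i+1)\ell)$, $i\in\Z$, independently with probability $1/K$. Let $E$ be the set of $x$ for which $x_2-ax_1$ is within $2\ell$ of a selected interval. Then $\bbP(x\in E)\le6/K$.

For fixed $x$, the $K$ numbers $x_2-ax_1+h_j$ lie in distinct intervals. At least one of these is selected with probability $1-(1-1/K)^K\ge1/2$. For the corresponding $j$, \eqref{thin} shows that $x-\Gamma(I_j)\subset E$.

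\smallskip
\emph{The case of large $\fD$.} Let $n=\lceil2/\eps\rceil$ and $m=\lceil\log_2(40n)\rceil$. If $C$ is large, then $\{h_j\}$ contains a finite set of order at least $n(m+1)+m$.

By \eqref{split}, a set of order at least $r+1$ has a subset of order at least $r$ and of at most half the diameter. Apply this $m$ times to each of the two sets in \eqref{split}. We find that a set $S$ of order at least $r+m+1$ has subsets $S_0$, $S_1$ of order at least $r$ such that
\[
d_S:=\min S_1-\max S_0>0,\qquad \diam S_i\le2^{-m}d_S .
\]
By iteration we obtain a complete binary tree of depth $n$. Its nodes are subsets of $\{h_j\}$, the children of $S$ are $S_0$ and $S_1$, and each leaf has at least $2^m$ points.

Fix an index for each of the values $h_j$ that occur. For a leaf $F$, let $j(F)$ be the index of $\min F$. For an interior node $S$, let $b_S=\max S_0$ and $a_S=a_k$, where $k$ is the index of $\max S_1$.

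Let $F\subset S_i$ be a leaf, let $j=j(F)$, and let $j'$ be the index of $\max F$. Then $j+m\le j'\le k$, and \eqref{ah} gives
\[
2^j(a_S-a_j)\le(h_{j'}-h_j)+2^{-m}(h_k-h_{j'})\le4\cdot2^{-m}d_S .
\]
Moreover $|h_j-b_S-i\,d_S|\le2^{-m}d_S$. By \eqref{thin},
\begin{equation}\label{fit}
|\gamma(t)-a_St+b_S+i\,d_S|\le9\cdot2^{-m}d_S,\qquad t\in I_{j(F)} .
\end{equation}

For the interior nodes $S$ let $\omega_S$ be independent and uniformly distributed in $\R/\Z$. Put
\[
y_S(x)=\omega_S+\frac{x_2-a_Sx_1}{2d_S}\in\R/\Z,\qquad A_S=\{x:y_S(x)\in[0,\tfrac12)\}.
\]
Let $E$ be the set of $x$ for which there is a path from the root to a leaf with $x\in A_S$ for all interior nodes $S$ on the path.

For fixed $x$, the events $x\in A_S$ are independent and have probability $1/2$. Thus $\bbP(x\in E)=e_n$, where $e_0=1$ and
\[
e_{r+1}=\tfrac12\big(1-(1-e_r)^2\big)=e_r-\tfrac12e_r^2 .
\]
Since $1/e_{r+1}\ge1/e_r+1/2$, we have $e_n\le2/n\le\eps$.

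For the second inequality in \eqref{prob}, we fix $x$ and descend from the root. At the node $S$ there is exactly one $i\in\{0,1\}$ such that
\[
z_S:=y_S(x)+\frac{b_S}{2d_S}+\frac i2\in[0,\tfrac12),
\]
and we pass to $S_i$. The path leading to $S$ does not depend on $\omega_S$. So, given that the path reaches $S$, the number $z_S$ is uniformly distributed in $[0,\frac12)$. With probability at least $1-20n2^{-m}\ge1/2$, all the $z_S$ along the path are at distance more than $5\cdot2^{-m}$ from $\{0,\frac12\}$.

Suppose that this happens, and let $F$ be the leaf that is reached. By \eqref{fit}, for $t\in I_{j(F)}$ and every $S$ on the path, $y_S(x-\Gamma(t))$ is within $5\cdot2^{-m}$ of $z_S$. Hence $x-\Gamma(t)\in A_S$ for all these $S$, and $x-\Gamma(I_{j(F)})\subset E$.
\end{proof}

\begin{proof}[Proof of \eqref{low}]
Let $E$ be as in \eqref{prob}. Let $Q$ be a large square, and put $Q'=Q-\Gamma([0,1])$. By \eqref{dyadic} and Fubini's theorem,
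\[
\bbE\|M_\gamma\one_{E\cap Q'}\|_p^p\ge2^{-p-1}|Q|,\qquad \bbE\|\one_{E\cap Q'}\|_p^p\le\eps|Q'| .
\]
Letting $Q$ grow, we get $\|M_\gamma\|_{L^p\to L^p}^p\ge2^{-p-1}\eps^{-1}$. Now take $\eps$ as small as Proposition \ref{random} permits. If no $\eps<1$ is permitted, then \eqref{low} follows from $\|M_\gamma\|_{L^p\to L^p}\ge1$.
\end{proof}

\begin{proof}[Proof of (iii)$\Rightarrow$(iv) in Theorem \ref{main}]
Suppose that $\fN$ or $\fD$ is infinite. Deleting one index lowers each of them by at most $1$. The same quantity is therefore infinite for each of the rescaled curves $2^n\gamma(2^{-n}t)$, $n\ge1$.

Apply Proposition \ref{random} to these curves with $\eps=2^{-n-2}$ and scale back. We obtain random sets $E_n$ such that, for each $x$, we have $\bbP(x\in E_n)\le2^{-n-2}$, and with probability at least $1/2$ the set $E_n$ contains $x-\Gamma(I_j)$ for some $j<-n$.

Let $E=\bigcup_nE_n$. Then $\bbP(x\in E)\le1/4$. By Fatou's lemma, with probability at least $1/2$ we have $x-\Gamma(I_j)\subset E$ for infinitely many $j$. By Fubini's theorem, for some realization of $E$ there is a set of positive measure on which
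\[
\one_E(x)=0\qquad\text{and}\qquad\limsup_{r\to0}\frac1r\int_0^r\one_E(x-\Gamma(t))\,dt\ge\frac12 .
\]
So \eqref{diff} fails for $f=\one_E$.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}

Let $\gamma_0(t)=t\log_2t$. Then
\[
(t,\gamma_0(t))=t^D(1,0),\qquad D=\begin{pmatrix}1&0\\ 1/\log2&1\end{pmatrix}.
\]
By the theorem of Stein and Wainger on homogeneous curves \cite[Part II]{SW}, the maximal operator along an orbit of $t^D$ is bounded on $L^p$ for $p>1$ whenever the eigenvalues of $D$ have positive real parts. Thus $M_{\gamma_0}$ is bounded on $L^p$ for all $p>1$. We shall replace some short arcs of this curve by their chords.

For $0<\theta\le1/4$ and $j\in\Z$, let $\sigma_j^\theta$ be the measure $2^{-j}dt$ on the chord of the graph of $\gamma_0$ over the interval $[\frac54 2^j,(\frac54+\theta)2^j]$. It has mass $\theta$. The linear map $2^D$ carries $\sigma_j^\theta$ to $\sigma_{j+1}^\theta$ and increases slopes by $1$. Hence the $L^p$ norm of the operator $f\mapsto\max_j\sigma_j^\theta*|f|$, with $j$ ranging over $N$ consecutive integers, depends only on $p$, $N$ and $\theta$. We denote it by $\cC_p(N,\theta)$.

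\begin{lem}\label{chords}
For $1\le p<\infty$ and $N\ge4$ we have $\cC_p(N,\theta)\ge c\,\theta N^{3/p-2}$.
\end{lem}

\begin{proof}
Let $1\le j\le N$. After a shear, the $j$-th chord lies on a line $x_2=jx_1-b_j$. With $\|\cdot\|$ the distance to $\Z$, consider the $\theta\Z^2$-periodic sets
\begin{align*}
F&=\{x:\|x_1/\theta\|\le N^{-2},\ \|x_2/\theta\|\le2N^{-1}\},\\
A_j&=\{x:\|(x_2-jx_1+b_j)/\theta\|\le N^{-1}\}.
\end{align*}
The set $F$ has density $8N^{-3}$.

If $x\in A_j$ and $\|(x_1-t)/\theta\|\le N^{-2}$, then $x-(t,jt-b_j)\in F$. The parameter interval of the $j$-th chord consists of $2^j$ full periods. So $\sigma_j^\theta*\one_F\ge2\theta N^{-2}$ on $A_j$.

On the torus $\R^2/\theta\Z^2$ the sets $A_j$ have normalized measure $2/N$, and they are pairwise independent because their slopes are distinct integers. Thus $\sum_j\one_{A_j}$ has mean $2$ and mean square at most $6$. By the Cauchy--Schwarz inequality, $\bigcup_jA_j$ has density at least $2/3$. Restricting $\one_F$ to large squares, we find
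\[
\cC_p(N,\theta)^p\ge\tfrac23\,(2\theta N^{-2})^p\,\frac{N^3}{8}. \qedhere
\]
\end{proof}

Let $1<p_0<3/2$, and put $\theta_n=2^{-n}$ for $n\ge4$. We have $\cC_{p_0}(1,\theta_n)=\theta_n\le n^{-2}$. When $N$ increases by $1$, the number $\cC_{p_0}(N,\theta_n)$ increases by at most $\theta_n$, and by Lemma \ref{chords} it tends to infinity with $N$. We can therefore choose $N_n$ such that
\begin{equation}\label{choice}
n^{-2}\le\cC_{p_0}(N_n,\theta_n)\le2n^{-2}.
\end{equation}
Take disjoint intervals of indices $J_n$ with $\#J_n=N_n$. For $j\in J_n$ replace the arc of $\gamma_0$ over $[\frac54 2^j,(\frac54+\theta_n)2^j]$ by its chord. The resulting function $\gamma$ is convex and agrees with $\gamma_0$ near every $2^j$.

By \eqref{dyadic},
\[
M_\gamma f\le4M_{\gamma_0}f+2\sum_{n\ge4}\max_{j\in J_n}\sigma_j^{\theta_n}*|f| .
\]
So \eqref{choice} shows that $M_\gamma$ is bounded on $L^{p_0}$, and hence on $L^p$ for all $p\ge p_0$.

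Now let $1\le p<p_0$. Since $\cC_\infty(N,\theta)=\theta$, interpolation gives
\[
n^{-2}\le\cC_{p_0}(N_n,\theta_n)\le\cC_p(N_n,\theta_n)^{p/p_0}\,2^{-n(1-p/p_0)} .
\]
Thus $\cC_p(N_n,\theta_n)\to\infty$. Since $\sigma_j^{\theta_n}\le\mu_j$ for $j\in J_n$, the operator $M_\gamma$ is unbounded on $L^p$. \qed

\end{document}
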